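# The strong Arnold conjecture for complete intersections and coadjoint orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide the strong (degenerate) Arnold conjecture for all smooth complete intersections and all compact coadjoint orbits. A hypersurface of degree $d$ in $\mathbb{CP}^{n+1}$ satisfies it if and only if $d=1$ or $d\ge 2n$. A coadjoint orbit satisfies it if and only if it is a projective space. On a monotone compact Hermitian symmetric space, the least number of fixed points equals the minimal Chern number. The cubic surface has a smooth Hamiltonian diffeomorphism with exactly one fixed point.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, with minimal Chern number $N$. Let $\operatorname{Arn}(M)$ be the least number of fixed points of a smooth Hamiltonian diffeomorphism. Let $\operatorname{Crit}(M)$ be the least number of critical points of a smooth function. Degenerate points are allowed. The *strong Arnold conjecture* for $M$ is the inequality
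$$\operatorname{Arn}(M)\ge \operatorname{Crit}(M).$$
Since $[\omega]^n\neq0$, we always have $\operatorname{Crit}(M)\ge n+1$.

### Previous results

The conjecture holds for surfaces, for $\mathbb{CP}^n$ [Fo], and for symplectically aspherical manifolds [RO]. For negatively monotone manifolds, Lê and Ono [LO] proved a cup-length bound when $N\ge n$, and Gong [Go] proved $\operatorname{Arn}\ge n+1$ when $N\ge n-1$. Monotone flag manifolds $G/P$ satisfy $\operatorname{Arn}\ge N$ ([Sc, Cor. 1.3], [Go]).

The conjecture was disproved in 2026, on the quadric threefold by OpenAI [O] and on $S^2\times S^2$ by Jiao [J]. Two later papers go further.

* Blakey and Krutowski [BK] computed $\operatorname{Arn}$ for the quadrics $Q^n$ with $n\ne4$ and bounded it for several isotropic Grassmannians. For the Lagrangian Grassmannian $LG(m,2m)$ their bounds are $m+1$ and roughly $m^2/4$. They raise the problem of determining $\operatorname{Arn}$.
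* Jiao and Yuan [JY] showed that $\operatorname{Arn}\in\{1,2\}$ if $2n\geq6$ and some sphere of Chern number zero has sufficiently small positive area. This hypothesis fails on every positively or negatively monotone manifold.

### New results

**Theorem A.** *Let $M\subset\mathbb{CP}^r$ be a smooth complete intersection of complex dimension $n\ge2$. Let $\omega$ be the Fubini–Study form in the hyperplane class, and write $c_1(M)=k[\omega]$. The strong Arnold conjecture holds for $M$ if and only if $M$ is a linear subspace or $k\le 2-n$.*

*The same is true for every simply connected smooth variety $M\subset \mathbb{CP}^r$ with $n\ge3$, torsion-free homology and $H^2(M;\mathbb Z)=\mathbb Z[\omega]$.*

For a hypersurface of degree $d$ we have $k=n+2-d$, so the conjecture fails exactly when $2\le d\le 2n-1$.

**Theorem B.** *Let $M$ be any positive-dimensional coadjoint orbit of a compact connected Lie group. The strong Arnold conjecture holds for $M$ if and only if $M$ is a complex projective space.*

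**Theorem C.**

1. *Every monotone Hermitian symmetric space of compact type has $\operatorname{Arn}=N$.*
2. *Every monotone coadjoint orbit of a compact simple group has $\operatorname{Arn}\le h$, where $h$ is the Coxeter number.*
3. *A del Pezzo surface of degree at least $3$, other than $\mathbb{CP}^2$ and $\mathbb{CP}^1\times\mathbb{CP}^1$, with a Kähler form in the class $c_1$, has $\operatorname{Arn}=1$.*
4. *A smooth quintic threefold has $\operatorname{Arn}=2$.*

For example, $\operatorname{Arn}(Gr(a,m))=m$, whereas $\operatorname{Crit}=a(m-a)+1$. Likewise $\operatorname{Arn}(LG(m,2m))=m+1$ and $\operatorname{Arn}(OG(m,2m+1))=2m$, which closes those gaps in [BK]. To my knowledge, part 3 gives the first smooth examples with one fixed point in dimension four, the lowest possible dimension. We do not find the exact value of $\operatorname{Arn}$ for all the manifolds in Theorems A and B.

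### Method

Lerman and Tokieda [LT] study the dynamics near an invariant isotropic torus $L$ through the normal form $T^*L\times V$. They separate the drift along $L$ from a Hamiltonian on the symplectic slice $V$, solve their problem in the model, and carry the orbits back. Our model has a similar form, with $L$ an interval through several fixed points of equal action. No invariant interval is given in advance, so we create one and then merge the fixed points in the model (Theorem D).

Collapsing an invariant tree comes from the $C^0$ counterexample of [BHS], and merging critical points goes back to Takens [T]. Smooth merging of fixed points appears in [J] and [JY], and in a strategy of Abouzaid and Shelukhin reported in [BK]. For $2n\ge6$, Theorem D is essentially [JY, Prop. 2.8].

The new ingredients are:

* a time-ordering argument that makes merging work in dimension four (§3);
* a lower bound that reaches the exact threshold (§4);
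* Hamiltonians whose action gaps match the areas of spheres, built from ball packings (§5) and from the Weyl vector (§6).

## 2. Conventions and the merging theorem

We use $\iota_{X_F}\omega=-dF$. Let $\phi_t$ be the flow of $F_t$ and put $\phi=\phi_1$. A *capped fixed point* $\bar p$ is a fixed point $p$ together with a homotopy class of discs $w$ spanning its orbit. Its action is
$$\mathcal A(\bar p)=\int_0^1F_t(\phi_tp)\,dt-\int w^*\omega .$$
If $p$ is nondegenerate, $\mu(\bar p)$ denotes its Conley–Zehnder index. We normalize it so that a critical point of a small Morse function, with the constant capping, has $\mu=\operatorname{ind}-n$. Recapping by a sphere $A$ changes $(\mathcal A,\mu)$ by $(-\omega(A),-2c_1(A))$.

We use three standard facts [SZ]. The symplectic matrices $\Psi$ without eigenvalue $1$ form two path components, distinguished by the sign of $\det(1-\Psi)$. For a path of index $\mu$ from $1$ to $\Psi$, this sign is $(-1)^{n+\mu}$. Two paths from $1$ to $\Psi$ with the same index are homotopic rel endpoints.

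**Theorem D.** *Let $n\ge2$ and let $\operatorname{Fix}\phi$ be finite. Let $p_0,\dots,p_\ell$ be distinct nondegenerate fixed points with cappings of equal action. Suppose that for some integer $m$,*
$$|\mu(\bar p_i)-2m|\le n-1\qquad(0\le i\le \ell).\tag{1}$$
*Then there is a Hamiltonian diffeomorphism $\psi$, generated by a Hamiltonian vanishing near all the other fixed points, such that*
$$\operatorname{Fix}(\psi\phi)=\operatorname{Fix}\phi\setminus\{p_1,\dots,p_\ell\}.$$

The other fixed points keep their actions and indices, so the theorem can be applied to several disjoint groups in turn. Taking $2m=\min\mu(\bar p_i)+n-2$ shows that (1) holds whenever

$$\text{all }\mu(\bar p_i)\equiv n \pmod 2,\ \text{ and any two differ by at most }2n-4.\tag{2}$$

## 3. Proof of Theorem D

### 3.1. The model

Write $\mathbb R^{2n}=T^*\mathbb R\times V$ with $V=\mathbb C^{n-1}$, coordinates $(x,y,z)$, and symplectic form $dy\wedge dx+\omega_V$. Identify $\mathbb R$ with the $x$-axis. Put
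$$I=[-\tfrac23,\ell+\tfrac23],\qquad \hat I=[-1,\ell+1],\qquad W=\{-1<x<\ell+1\}\subset\mathbb R^{2n}.$$

By (1), there is a smooth family of quadratic forms $Q_x$ on $V$ such that $Q_i$ is nondegenerate of Morse index $\mu(\bar p_i)-2m+n-1$ for $i=0,\dots,\ell$. Set
$$H=y\sin\pi x+Q_x(z).$$
Its flow $\varphi_H^t$ is complete and preserves the axis, on which $\dot x=\sin\pi x$. Its critical points in $W$ are $0,\dots,\ell$. They are nondegenerate, with Morse indices $\mu(\bar p_i)-2m+n$.

The scaling $S_\lambda(x,y,z)=(x,\lambda^2y,\lambda z)$ multiplies both $H$ and the symplectic form by $\lambda^2$. It therefore commutes with the flow.

**Lemma 1.** *For small $\varepsilon>0$, the map $\theta=\varphi_H^\varepsilon$ has the following properties.*

*(a) Its fixed points in $W$ are $0,\dots,\ell$. They are nondegenerate, with Conley–Zehnder indices $\mu(\bar p_i)-2m$.*

*(b) For every neighbourhood $\Omega$ of $I$ there is a map $\chi$, generated by a Hamiltonian compactly supported in $\Omega$, such that $0$ is the only fixed point of $\theta\chi$ in $W$.*

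*Proof.* At a fixed point $x$ is an integer. On each hyperplane $x=i$ the flow is linear, and (a) follows.

For (b), we first construct a function $H'$ whose only critical point in $W$ is $0$, and which equals $H$ outside a compact subset of $\{-\frac12\le x\le \ell+\frac12\}$.

Let $R=d(x)+y^2+|z|^2$. Here $d\ge0$ is smooth, vanishes exactly on $[0,\ell]$, and is at least $1$ outside $(-\frac12,\ell+\frac12)$. Let $\beta$ be smooth, positive and nondecreasing on $(0,\infty)$, with $\beta=1$ on $[1,\infty)$. The vector field $E=2y\partial_y+z\partial_z$ satisfies $EH=2H$ and $ER\geq0$, and
$$E(\beta(R)H)=\big(\beta'(R)\,ER+2\beta(R)\big)H .$$
At a critical point of $\beta(R)H$ off $[0,\ell]$ we therefore have $H=0$, and then $dH=0$. So $\beta(R)H$ has no critical point in $W\setminus[0,\ell]$.

Next we collapse the segment. Choose a smooth function $\kappa$ with $\kappa=0$ on $[0,\ell]$, $\kappa'>0$ elsewhere, and $\kappa(x)=x$ outside $(-\frac12,\ell+\frac12)$. Choose a compactly supported smooth function $b(y,z)\in[0,1]$ that equals $1$ only at the origin. The map
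$$P(x,y,z)=\big((1-b)x+b\kappa(x),\,y,\,z\big)$$
sends $[0,\ell]$ to $0$ and is a diffeomorphism between the complements. Put $H'=(\beta(R)H)\circ P^{-1}$ away from $0$, and $H'(0)=0$.

To make $H'$ smooth, take $\beta=\sum_{j\ge1}\epsilon_j\beta_j$, where $\beta_j$ is smooth and nondecreasing, vanishes on $[0,2^{-j}]$, and equals $1$ on $[2^{1-j},\infty)$. Each function $(\beta_j(R)H)\circ P^{-1}$ vanishes near $0$, so it is smooth. Choose $\epsilon_j>0$ with sum $1$, decreasing so fast that the series for $H'$ converges in $C^\infty_{\rm loc}$. Then $H'$ is as required.

The isotopy $\chi_t=\varphi_H^{-t}\varphi_{H'}^t$ is generated by $(H'-H)\circ\varphi_H^t$. For small $t$ this Hamiltonian is supported in a fixed compact set $K\subset\{x\in I\}$ containing $[0,\ell]$. On $W\setminus K$, the map $\theta\chi_\varepsilon=\varphi_{H'}^\varepsilon$ equals $\theta$ and has no fixed point.

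Let $\Lambda$ be a Lipschitz constant for $X_{H'}$ on a large ball. The velocity of an $\varepsilon$-periodic orbit $w(t)$ through $K$ has mean zero, so $\max|\dot w|\le\varepsilon\Lambda\max|\dot w|$. For small $\varepsilon$ the orbit is therefore constant. Thus $0$ is the only fixed point of $\theta\chi_\varepsilon$ in $W$.

Finally, take $\chi=S_\lambda\chi_\varepsilon S_\lambda^{-1}$ with $\lambda$ so small that $S_\lambda K\subset\Omega$. ∎

Fix such a $\theta$. Fix also a symplectic embedding $e$ of a neighbourhood of $\hat I$ into $M$, such that $e(i)=p_i$ for $0\le i\le\ell$ and $e(\hat I)$ contains no other fixed point. To obtain $e$, squeeze a thin neighbourhood of $\hat I$ linearly into a Darboux ball disjoint from $\operatorname{Fix}\phi$. Then move the marked points to the $p_i$ by a Hamiltonian isotopy supported away from the other fixed points.

Our aim is to arrange $\phi e=e\theta$ near $I$ without changing $\operatorname{Fix}\phi$.

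### 3.2. Near the fixed points

**Lemma 2** (compare [JY, Lemma 2.3]). *After composing $\phi$ with a Hamiltonian isotopy supported near the $p_i$, we may assume that $\phi e=e\theta$ near $\{0,\dots,\ell\}$. The fixed set, actions and indices are unchanged.*

*Proof.* Work in a Darboux chart centred at $p_i$. The germs $\phi$ and $e\theta e^{-1}$ have indices of the same parity. Rescale each to its linear part, and join the linear parts through matrices without eigenvalue $1$. This gives a smooth path $\vartheta_s$ of symplectic germs with a nondegenerate fixed point at $0$. For some $c>0$ we have $|\vartheta_s^{-1}w-w|\ge c|w|$ near $0$, uniformly in $s$.

The generating Hamiltonians of this path are $O(|w|^2)$. When they are cut off at a small scale $r$, their vector fields are bounded by $C|w|$, with $C$ independent of $r$ and $s$. Fix $\tau>0$ with $\exp(C\tau)-1<c$.

Suppose $\phi=\vartheta_s$ near $0$. Choose $r$ so small that $\phi^{-1}=\vartheta_s^{-1}$ on the support of the cutoff. Let $\psi$ be the cut-off flow from time $s$ to time $s+\tau$. For $w\ne0$ in the support we have $|\psi w-w|<c|w|$, so $\psi w\ne\phi^{-1}w$. Hence $\psi\phi$ has no new fixed points, and it equals $\vartheta_{s+\tau}$ near $0$.

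Finitely many such steps suffice. The Hamiltonians vanish at $p_i$, and $p_i$ stays fixed and nondegenerate throughout. So its action and index do not change. ∎

### 3.3. The obstruction vanishes

Let $\mathrm{Fr}\to M$ be the bundle of symplectic frames. For paths in $\mathrm{Fr}$ with common endpoints, write $\sigma\sim\sigma'$ if they are homotopic rel endpoints by a homotopy whose projection to $M$ has zero symplectic area. This relation respects concatenation, and common initial or final segments can be cancelled. The derivative of a symplectic embedding along an interval of the axis is a path in $\mathrm{Fr}$.

**Lemma 3.** *For $1\le i\le\ell$,*
$$D(\phi e)|_{[i-1,i]}\sim D(e\theta)|_{[i-1,i]}.\tag{3}$$
*This remains true if $\phi$ is composed with a flow whose Hamiltonian vanishes near $p_{i-1}$ and $p_i$.*

*Proof.* Let $U(t)$ be a based loop in $Sp(2n)$ of Maslov index $m$. Consider the two squares
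$$\Gamma(s,t)=D(\phi_te)(s),\qquad \Gamma'(s,t)=D(e\varphi_H^{\varepsilon t})(s)\,U(t).$$
They agree at $t=0$, and at $t=1$ they give the two paths in (3). The square $\Gamma'$ projects into an arc, so it has area zero. The square $\Gamma$ has area
$$\int_0^1\big(F_t(\phi_tp_i)-F_t(\phi_tp_{i-1})\big)\,dt.\tag{4}$$

For $j=i-1,i$, trivialize $TM$ over the capping of $p_j$, starting from the frame $De(j)$. The sides $\Gamma(j,\cdot)$ and $\Gamma'(j,\cdot)$ become paths in $Sp(2n)$ with the same endpoints and the same index $\mu(\bar p_j)$. So the capping lifts to a homotopy between these sides.

Gluing the two squares and the two lifted cappings gives a homotopy of area $\pm(\mathcal A(\bar p_i)-\mathcal A(\bar p_{i-1}))=0$. The last assertion follows from formula (4) applied to the additional flow. ∎

### 3.4. Extending the conjugacy

**Proposition 4.** *Let $C\subset I$ be a finite union of closed intervals containing a neighbourhood of $\{0,\dots,\ell\}$, and suppose $\phi e=e\theta$ near $C$. Let $J\subset I$ be a closed interval with $\theta(J)\cap J=\emptyset$, such that $J\cap C$ consists of one or both endpoints of $J$. In the second case, assume $D(\phi e)|_J\sim D(e\theta)|_J$.*

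*Then there is a map $\psi$, generated by a Hamiltonian vanishing near $Z=\operatorname{Fix}\phi\cup\phi e(C)$, such that $\operatorname{Fix}(\psi\phi)=\operatorname{Fix}\phi$ and $\psi\phi e=e\theta$ near $C\cup J$.*

*Proof.* Put $e_0=\phi e$ and $e_1=e\theta$. We may compose $\phi$ with any sufficiently small Hamiltonian flow supported in a fixed compact subset of $M\setminus Z$. This changes neither the fixed set nor the hypotheses. Generic perturbations of this kind are obtained by applying Sard's theorem to a finite-dimensional family of such flows.

**Step 1: a homotopy of arcs.** The set $e_0(J)\cap Z=e\theta(J\cap C)$ misses $e(J)$. Since $1+1<2n$, a generic perturbation of $\phi$ gives $e_0(J)\cap e(J)=\emptyset$.

Choose a closed interval $J_0\subset J\setminus C$ by removing from $J$ short collars of $J\cap C$, so that $e_0=e_1$ near $\overline{J\setminus J_0}$. Call an end of $J_0$ *anchored* if a collar was removed there. Let $\Pi=J_0\times[0,1]$. Choose a smooth homotopy $u:\Pi\to M$ from $e_0|_{J_0}$ to $e_1|_{J_0}$, stationary near the anchored ends, and write $u_t=u(\cdot,t)$.

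If both ends are anchored, the hypothesis lets us require:

(†) $u$ has area zero and lifts to a homotopy rel endpoints from $De_0$ to $De_1$.

Property (†) is invariant under homotopies of $u$ rel $\partial\Pi$.

The prescribed values of $u$ miss the set $Z\cup e(J)$, which is a finite union of points and compact arcs. Since $2+1<2n$, we may assume that all of $u(\Pi)$ misses it.

**Step 2: ordering the intersections in time.** Consider
$$\Sigma=\{(a,b)\in\Pi\times\Pi:\ u(a)=\phi(u(b))\}.$$
By Step 1, the compact set $u(\Pi)\cap\phi u(\Pi)$ misses $Z\cup e_0(J)$. We can therefore compose $\phi$ with small flows supported near this compact set, without changing $e_0$ near $C\cup J$. Keep $u$ fixed. A generic perturbation achieves the following.

* The set $\Sigma$ is finite and lies in the interior of $\Pi\times\Pi$. Indeed, it is defined by $2n\ge4$ equations in four unknowns, or in at most three unknowns on the boundary.
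* No point of $\Pi$ is both a first entry and a second entry of pairs in $\Sigma$. Indeed, the condition $(a',a),(a,b)\in\Sigma$ consists of $4n$ equations in six unknowns. It involves the values of $\phi$ at $u(a)$ and $u(b)$. These points are a definite distance apart, because $u(a)=\phi u(b)$ and $u(\Pi)$ misses $\operatorname{Fix}\phi$. So the two values can be perturbed independently.

The first entries and the second entries thus form disjoint finite sets in the interior of $\Pi$. An isotopy of $\Pi$ supported in its interior moves the first entries into $\{t>\frac12\}$ and the second entries into $\{t<\frac12\}$. After reparametrizing $u$ accordingly, we have
$$u(s,t)\ne\phi(u(s',t'))\qquad\text{for all }s,s'\in J_0\text{ and all }t\le t'.\tag{5}$$
By compactness, (5) survives $C^0$-small changes of $u$. It also survives nondecreasing reparametrizations of $t$. From now on $\phi$ is fixed.

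**Step 3: an exact isotopy.** Extend $u_t$ by $e_0$ over the rest of $C\cup J$. Since $3<2n$, a small generic change makes every $u_t$ an embedding. We may take $u_t$ independent of $t$ near $t=0$ and $t=1$.

Suppose both ends are anchored. Let $a(t)$ be the area swept out up to time $t$. By (†), it vanishes near $t=0$ and $t=1$. We make it vanish identically by inserting a spiral, as in [BHS] and [JY, Lemma 2.7].

Choose a bump function $\eta(s)\not\equiv0$ supported in the interior of $J_0$, where $u$ is stationary. Choose $r\in C_c^\infty(0,1)$ equal to $1$ on $\operatorname{supp}a$. On $\operatorname{supp}\eta$, replace $u_t(s)$ by $e_0(s,0,\zeta_t(s))$, where
$$\zeta_t(s)=j^{-1/2}\eta(s)\big(r(t)\cos js+\sqrt{-1}\,b(t)\sin js\big)\in\mathbb C\subset V .$$
By Stokes' theorem, this changes $a(t)$ by $\pm r(t)b(t)\gamma_j$, where
$$\gamma_j=j^{-1}\int\eta\cos(js)\,d(\eta\sin js)\longrightarrow\tfrac12\int\eta^2>0\qquad(j\to\infty).$$
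Take $b=\mp a/\gamma_j$ with $j$ large. The change is $C^0$-small and the new piece is a graph over the axis. So the $u_t$ remain embeddings, (5) and (†) persist, and now $a\equiv0$.

Prescribe $dK_t=-\iota_{\partial_tu}\omega$ along $u_t$, with $K_t=0$ at an anchored end. If the other end is also anchored, then $K_t$ vanishes there too, since its value is $\pm a'(t)$.

Given $\delta>0$, extend these $1$-jets to Hamiltonians $K_t$ supported within distance $\delta$ of $u_t(J_0)$. We take them to vanish near $Z\cup e_0(\overline{J\setminus J_0})$. Their flow $\psi_t$ satisfies $\psi_te_0=u_t$ on $C\cup J$.

**Step 4: matching the germs.** The symplectic germ $g=e_1^{-1}\psi_1e_0$ fixes $J_0$ pointwise and is the identity near the anchored ends. If both ends are anchored, the loop $Dg|_{J_0}$ is contractible in $Sp(2n)$. To see this, compare the lift of $u$ in (†) with the lift $D(\psi_te_0)$. They differ by a map $\Pi\to Sp(2n)$ that equals $Dg$ on the top side and $1$ on the other three sides.

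Along the axis, $Dg$ fixes $\partial_x$ and hence preserves $dy$. So the $y$-component of $g$ is $y+O(|(y,z)|^2)$. By Taylor's formula, $S_\lambda^{-1}gS_\lambda$ extends smoothly to $\lambda=0$, with limit
$$g_B(x,y,z)=\big(x,\ y+q_x(z),\ B(x)z\big),$$
where $q_x$ is quadratic. A map of this form is symplectic exactly when $B(x)\in Sp(V)$ and $q_x(z)=\frac12\omega_V(B'(x)z,B(x)z)$.

The path $B$ contracts to the constant path $1$, rel neighbourhoods of the anchored ends. With one anchored end this is automatic. With two, it follows because $\pi_1Sp(2n-2)\to\pi_1Sp(2n)$ is an isomorphism for $n\ge2$.

Thus $g$ is joined to the identity through symplectic germs that fix $J_0$ pointwise and are the identity near the anchored ends. The generating Hamiltonians are constant along $J_0$, and we normalize this constant to be zero. They then vanish near the anchored ends. Transport them by $e_1$ and cut them off within distance $\delta$ of $u_1(J_0)$.

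This continues $K_t$ and $\psi_t$ over $1\le t\le2$. The map $\psi=\psi_2$ satisfies $\psi e_0=e_1$ near $C\cup J$. Put $u_t=u_1$ for $t\geq1$.

**Step 5: no new fixed points.** Suppose $\psi\phi(w)=w$ but $\phi(w)\ne w$. The trajectory $t\mapsto\psi_t(\phi w)$ runs from $\phi w$ to $w$. Let $t\le t'$ be the infimum and supremum of the times at which it moves. Then $\phi w$ lies within $\delta$ of $u_t(J_0)$, and $w$ lies within $\delta$ of $u_{t'}(J_0)$.

For small $\delta$ this contradicts (5), by compactness, since $\phi$ and $u$ were fixed before $\delta$ was chosen. The old fixed points remain fixed, because $K_t$ vanishes near them. ∎

### 3.5. End of the proof

By Lemma 2, we have $\phi e=e\theta$ near a union $C$ of small closed intervals around $0,\dots,\ell$. Divide the rest of $I$ into finitely many intervals $J$ so short that $\theta(J)\cap J=\emptyset$.

Add these to $C$ one at a time, using Proposition 4. Work from left to right inside each $[i-1,i]$, and outwards at the two ends of $I$. An interval meets $C$ at both endpoints only when it is the last one in some $[i-1,i]$. In that case the extra hypothesis follows from (3) by cancellation. We obtain $\phi e=e\theta$ near $I$, with the fixed set unchanged.

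Choose a neighbourhood $\Omega\subset W$ of $I$ on which this identity holds. Take it so small that $e$ is defined and injective on $\Omega\cup\theta\Omega$, and that $e(\Omega)$ contains no other fixed point. Take $\chi$ from Lemma 1 and set $\phi'=\phi\circ(e\chi e^{-1})$.

Outside $e(\Omega)$ we have $\phi'=\phi$. On $\Omega$ we have $\phi'e=e\theta\chi$, so $p_0$ is the only fixed point of $\phi'$ in $e(\Omega)$. Every Hamiltonian used vanishes near the other fixed points. ∎

## 4. The lower bound

Assume in this section that $n\geq 2$ and that $\omega(\pi_2M)$ is discrete. Assume also that $M$ is weakly monotone: no sphere class has $\omega(A)>0$ and $3-n\le c_1(A)<0$.

Fix a Hamiltonian whose time-one map $\phi$ has finitely many fixed points. With rational coefficients, let $c(a)$ be the spectral invariant of a quantum homology class $a\neq 0$. Let $HF_*(\bar x)$ be the local Floer homology of a capped fixed point. We use three published results.

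**(F1)** If $v\in H_{<2n}(M)$ and $v*a\ne0$, then $c(v*a)<c(a)$ [GG1, Prop. 6.2].

**(F2)** If $a\ne0$ has degree $j$, then some $\bar x$ has $\mathcal A(\bar x)=c(a)$ and $HF_{j-n}(\bar x)\ne0$ ([GG3, Lemma 3.2], [CGG, §2]).

**(F3)** Let $2\nu$ be the dimension of the generalized $1$-eigenspace of $D\phi(x)$. Up to a degree shift, $HF_*(\bar x)$ is the local Morse homology of an isolated critical point of a function on $\mathbb R^{2\nu}$. If $\nu=n$, the shift is congruent to $n$ modulo $2$ [GG2, §§3–4].

**Lemma 5.** *If $HF_*(\bar x)$ is nonzero in two degrees congruent to $n$ modulo $2$, then these degrees differ by at most $2n-4$.*

*Proof.* The local Morse homology of a local extremum lies in a single degree. That of any other isolated critical point in $\mathbb R^{2\nu}$ lies in degrees $1,\dots,2\nu-1$. If $\nu<n$, the claim follows from (F3). If $\nu=n$, the two degrees correspond to even Morse degrees, and these lie in $[2,2n-2]$. ∎

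The following refines the grading arguments of [LO], [GG1] and [Go].

**Proposition 6.** *Suppose $\omega(\pi_2M)$ is discrete and every sphere class with $\omega(A)>0$ has $c_1(A)\le2-n$. Then $\operatorname{Arn}(M)\ge n+1$.*

*Proof.* The hypothesis implies weak monotonicity. Let $v$ be Poincaré dual to a rational class close to $[\omega]$. The quantum powers $v^{*j}$, $0\le j\le n$, are nonzero because their classical terms are. By (F1) and (F2), there are capped fixed points $\bar x_0,\dots,\bar x_n$ with strictly decreasing actions and $HF_{n-2j}(\bar x_j)\ne0$.

Suppose $x_i=x_j$ with $i<j$. Then $\bar x_j$ is $\bar x_i$ recapped by a class $A$ with $\omega(A)>0$. So $HF_*(\bar x_i)$ is nonzero in degrees $n-2i$ and $n-2j+2c_1(A)$. Their difference is
$$2(j-i)-2c_1(A)\ge2n-2,$$
contradicting Lemma 5. ∎

## 5. Ball packings

### 5.1. Slow functions with large gaps

Call a Morse function $F$ *slow* if neither its flow, nor its linearized flow at any critical point, has a nonconstant periodic orbit of period at most $1$. The fixed points of its time-one map are then exactly its critical points, and they are nondegenerate. With constant cappings they satisfy $\mathcal A=F$ and $\mu=\operatorname{ind}-n$.

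Small multiples of any Morse function are slow. If $F$ is slow, so is $tF$ for $0<t\le1$.

Call a Morse function on $M^{2n}$, $n\geq2$, *tidy* if:

* it has exactly $n+1$ critical values;
* it has one local minimum, one local maximum, and no critical point of index $1$ or $2n-1$;
* all critical points on the second-lowest critical level have index $2$.

The level sets of a tidy function are connected. Takens' theorem [T, Prop. 2.9] replaces the critical points on a connected level by a single one. So a symplectic manifold with a tidy function has $\operatorname{Crit}(M)=n+1$.

**Lemma 7.** *All manifolds with $n\ge2$ in Theorems A, B and C have tidy functions.*

*Proof.* Coadjoint orbits and del Pezzo surfaces have Morse functions with only even indices. So do complete intersection surfaces [Ma]. It suffices to make these functions self-indexing.

In the remaining cases, $n\ge3$ and $M$ is simply connected with torsion-free homology. For complete intersections this follows from the Lefschetz hyperplane theorem, which also gives $H^2(M;\mathbb Z)=\mathbb Z[\omega]$.

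By Smale [Sm], there is a self-indexing Morse function with exactly $b_j(M)$ critical points of index $j$. All its incidence numbers vanish. For $2\le j\le n-1$, the level between indices $2j-1$ and $2j$ is simply connected. The Whitney trick [Mi, §6] therefore makes the ascending and descending spheres in that level disjoint. By [Mi, Thm. 4.1], the points of indices $2j-1$ and $2j$ can then be put on one level. ∎

A *ball of capacity $c$* is a symplectically embedded copy of $\{\pi|w|^2\le c\}\subset\mathbb C^n$.

**Lemma 8.** *Suppose $M$ has a tidy function and contains disjoint balls $B_\pm$ of capacities $c_\pm$. For any $a_\pm\in(0,c_\pm)$, there is a slow tidy function whose two lowest critical values differ by $a_-$ and whose two highest differ by $a_+$.*

*Proof.* Let $F$ be tidy and let $\kappa>0$ be small. The Morse lemma identifies $\{F\le\min F+\kappa c_-\}$ with the standard ball of capacity $c_-$, smoothly and preserving orientation, so that $F=\min F+\kappa\pi|w|^2$. The same holds at the maximum, with $F=\max F-\kappa\pi|w|^2$. By the disc theorem, after composing $F$ with a diffeomorphism we may assume that these two parametrized balls are $B_\pm$.

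Choose $\tau>0$ such that $\tau F$ is slow. Let $g$ be a function with $0<g'<1/\kappa$ on $F(B_\pm)$ and $0<g'\le\tau$ elsewhere.

On $B_\pm$, the flow of $g\circ F$ rotates each sphere by $\kappa g'<1$ turns per unit time. Elsewhere it follows the flow of $F$ with time factor at most $\tau$. Hence $g\circ F$ is slow. The intervals $F(B_\pm)$ have lengths $\kappa c_\pm$, so $g$ can be chosen to give the gaps $a_\pm$. ∎

**Proposition 9.** *Suppose $M$ has a tidy function and a sphere class $A$ with $\omega(A)>0$. Then $\operatorname{Arn}(M)\le n$ in each of the following cases.*

*(a) $2\le c_1(A)\le2n-2$, and $M$ contains two disjoint balls of total capacity greater than $\omega(A)$.*

*(b) $3-n\le c_1(A)\le1$, and $M$ contains a ball of capacity greater than $\omega(A)$.*

*Proof.* (a) By Lemma 8 and rescaling, there is a slow tidy function with $\max-\min=\omega(A)$. Recap its maximum by $A$. It now has the same action as the minimum, and the two indices are $n-2c_1(A)$ and $-n$. Condition (2) holds, so Theorem D merges these two points. Each of the $n-1$ intermediate critical levels satisfies (1) with $m=0$ and merges to one point.

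(b) Choose any small second ball and apply Lemma 8 with $a_-=\omega(A)$. Recap the points of the second-lowest level by $A$. They now have the action of the minimum and index $2-n-2c_1(A)$. Condition (2) holds, so the two lowest levels merge to one point. Each of the other $n-1$ levels contributes one point. ∎

### 5.2. Finding the balls

We use a theorem of McDuff and Polterovich [MP, Cor. 2.1.D]. Let $(M,\omega)$ be closed and Kähler, and blow up points $p_i$, with exceptional divisors $E_i$. If the class $[\omega]-\sum c_iE_i$ on the blow-up is Kähler, then $M$ contains disjoint balls of capacities $c_i$.

Recall that ampleness is an open condition. Also, a line bundle is ample if some positive power is globally generated and it has positive degree on every curve, since the associated morphism is then finite.

**Lemma 10.** *Let $M\subset\mathbb{CP}^r$ be smooth of dimension $n\ge2$, with hyperplane class $L$.*

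*(a) If no line in $M$ passes through $p$, then $L-E_p$ is ample on the blow-up at $p$.*

*(b) If $M$ is not linear, there are $p,q\in M$ such that $2L-E_p-E_q$ is ample on the blow-up at $p$ and $q$.*

*Proof.* The class $L-E_p$ is globally generated and defines the projection from $p$. On the blow-up at $p$, the only curves of degree zero are the proper transforms of lines through $p$. This proves (a).

For (b), choose $p,q$ so that the line $\overline{pq}$ is not contained in $M$. Both $L-E_p$ and $L-E_q$ are globally generated. The first is positive on curves in $E_p$, and the second on curves in $E_q$. Any other curve of degree zero for both would be a line through $p$ and $q$. So their sum is positive on every curve. ∎

### 5.3. Proof of Theorem B

Projective space is covered by [Fo]. Let $M=G/P$ be any other orbit, so that $n\geq2$.

Its symplectic form is Kähler, with class $\sum\lambda_iL_i$ and all $\lambda_i>0$. Here the $L_i$ are the globally generated classes dual to the Schubert curves $A_i$, and $L=\sum L_i$ is very ample. Let $A$ be a Schubert curve of least area $a=\min\lambda_i$.

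By Lemma 10(b), the class $L-c(E_p+E_q)$ is ample for some $c>\frac12$. Since $[\omega]-aL$ is nef, the class $[\omega]-ac(E_p+E_q)$ is Kähler. So $M$ contains two disjoint balls of total capacity $2ac>\omega(A)$.

Under $L$, the curve $A$ is a line. Its normal bundle in $M$ is globally generated and is a subbundle of a sum of copies of $\mathcal O(1)$. Hence $2\le c_1(A)\le n+1$. For $n\ge3$ this gives $c_1(A)\le2n-2$. For $n=2$ we have $M=\mathbb{CP}^1\times\mathbb{CP}^1$ and $c_1(A)=2$.

Proposition 9(a) now gives $\operatorname{Arn}(M)\le n<\operatorname{Crit}(M)$. ∎

### 5.4. Proof of Theorem C(3)

The blow-up of $M$ at two general points is again a del Pezzo surface, so $c_1(M)-E_p-E_q$ is ample. Hence $M$ contains two disjoint balls, each of capacity greater than $1$.

Apply Lemma 8 with $a_\pm=1$. After adding a constant, we get a slow function whose critical points have $(\mathcal A,\mu)$ equal to $(-1,-2)$, $(0,0)$ or $(1,2)$. An exceptional sphere in $M$ has $\omega=c_1=1$. So every critical point has a capping with $(\mathcal A,\mu)=(0,0)$, and Theorem D merges them all into one point.

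At least one fixed point always exists, because the Euler characteristic is nonzero. ∎

### 5.5. Proof of Theorem A

By Lemma 7, $\operatorname{Crit}(M)=n+1$. The conjecture holds for linear $M$ by [Fo]. If $k\le2-n$, every sphere of positive area has $c_1(A)=k\,\omega(A)\le2-n$, so the conjecture holds by Proposition 6.

Now suppose that $M$ is not linear and $k\ge3-n$.

If $n=2$, then $M$ is a quadric, a cubic, or an intersection of two quadrics. The conjecture fails by Theorem B in the first case and by Theorem C(3) in the other two.

If $n\ge3$, the Hurewicz theorem gives a sphere class $A$ with $\omega(A)=1$ and $c_1(A)=k$. There are two cases.

*Case $k\ge2$.* The index of a Fano manifold is at most $n+1$, so $k\le2n-2$. Lemma 10(b) gives two disjoint balls of total capacity greater than $1$. Apply Proposition 9(a).

*Case $3-n\le k\le1$.* Every rational curve through a very general point is free [Ko, II.3.11], and so has Chern number at least $2$. Lines have Chern number $k\le1$, so no line passes through such a point. Lemma 10(a) gives a ball of capacity greater than $1$. Apply Proposition 9(b).

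In both cases $\operatorname{Arn}(M)\le n$. ∎

### 5.6. Proof of Theorem C(4)

Let $M$ be a smooth quintic threefold, so $c_1=0$. Choose very general points $p,q\in M$. No rational curve in $M$ passes through either of them, and the line $\overline{pq}$ is transverse to $M$ at both.

The class $D=L-E_p-E_q$ has finite base locus. By the Zariski–Fujita theorem [La, Rem. 2.1.32], a positive multiple of it is globally generated. It is positive on curves in the exceptional divisors.

Suppose $D$ has degree zero on the proper transform of an irreducible curve $Y\subset M$. Any hyperplane containing $\overline{pq}$ and a point of $Y$ off that line must then contain $Y$. So $Y$ lies in a plane containing $\overline{pq}$. By transversality, $Y$ has multiplicity at most one at $p$ and at $q$. Thus
$$\deg Y=\operatorname{mult}_pY+\operatorname{mult}_qY\le2 .$$
This makes $Y$ a rational curve through $p$ or $q$, a contradiction. Hence $D$ is ample, and $M$ contains two disjoint balls, each of capacity greater than $1$.

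Apply Lemma 8 with $a_\pm=1$ to the function from Lemma 7. The four critical levels have Conley–Zehnder indices $\{-3\}$, $\{-1\}$, $\{0,1\}$ and $\{3\}$. Recapping by a sphere of area $1$ does not change indices. So Theorem D merges the two lower levels, with $2m=-2$, and the two upper levels, with $2m=2$. Hence $\operatorname{Arn}(M)\le2$.

If there were only one fixed point, (F2) would give it local Floer homology in degrees $3$ and $-3$. This contradicts Lemma 5. ∎

## 6. Monotone orbits: proof of Theorem C(1) and C(2)

The case $n=1$ is the sphere, so assume $n\ge2$. The lower bound $\operatorname{Arn}\ge N$ is known for all monotone $G/P$ with $G$ semisimple ([Sc, Cor. 1.3], [Go]). We prove the upper bounds. Normalize $[\omega]=c_1$, so that $\omega(\pi_2M)=N\mathbb Z$.

First let $G$ be compact and simple. Identify $\mathfrak g$ with $\mathfrak g^*$ by the invariant inner product for which long roots have squared length $2$. Roots are normalized so that $\exp\xi$ rotates the root plane of $\alpha$ through the angle $2\pi(\alpha,\xi)$.

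Let $M$ be the orbit of a dominant $\lambda\in\mathfrak t$. For $\nu$ in the Weyl orbit of $\lambda$, let $R_\nu$ be the set of the $n$ roots with $(\alpha,\nu)>0$. The condition $[\omega]=c_1$ says that $\nu=\sum_{\alpha\in R_\nu}\alpha$.

Suppose that
$$0<(\alpha,\xi)<1\quad\text{for all positive roots }\alpha.\tag{6}$$
For $0<t\le1$, the centralizer of $\exp(t\xi)$ has Lie algebra $\mathfrak t$. Hence $F_\xi=(\,\cdot\,,\xi)$ is slow, and its critical points are the points $\nu$ of the Weyl orbit. With constant cappings,
$$\mathcal A(\nu)=\sum_{\alpha\in R_\nu}(\alpha,\xi),\qquad \mu(\nu)=\sum_{\alpha\in R_\nu}\operatorname{sign}(\alpha,\xi)\equiv n\pmod 2.\tag{7}$$
The quantity $\mu-2\mathcal A$ is unchanged by recapping.

**Proof of C(2).** Choose $\xi$ with $(\alpha,\xi)=\operatorname{ht}(\alpha)/h$. Positive roots have heights between $1$ and $h-1$, so (6) holds.

The weight $\lambda/N$ is integral, so $\nu-\lambda$ lies in $N$ times the root lattice. Thus $\mathcal A(\nu)-\mathcal A(\lambda)\in\frac Nh\mathbb Z$. After recapping, the fixed points fall into at most $h$ groups of equal action.

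Start from a simple root in $R_\lambda$ and add simple roots one at a time until the highest root is reached. This produces $h-1$ elements of $R_\lambda$, so $h\le n+1<2n$. By (7),
$$|\mu-2\mathcal A|\le n(1-2/h)<n-1 .$$
Indices within a group therefore differ by less than $2n-2$. By parity, they differ by at most $2n-4$. Condition (2) holds, and Theorem D gives $\operatorname{Arn}(M)\le h$. ∎

**Proof of C(1).** Consider first one irreducible factor. It is the orbit of $\lambda=c\varpi$, where $c>0$ and $(\varpi,\alpha)\in\{0,\pm1\}$ for every root $\alpha$. Let $\rho$ be half the sum of the positive roots, and take $\xi=\rho/c$.

To verify (6), let $\tilde\alpha$ be the highest root. Every other positive root has $(\alpha,\tilde\alpha)\in\{0,1\}$. Let $S$ be the set of those with value $1$. The involution $\alpha\mapsto\tilde\alpha-\alpha$ preserves $S$. Since $(\varpi,\tilde\alpha)=1$, exactly one root of each pair lies in $R_\lambda$. Therefore
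$$c=(\lambda,\tilde\alpha)=\sum_{\alpha\in R_\lambda}(\alpha,\tilde\alpha)=2+\tfrac12|S|,\qquad(\rho,\tilde\alpha)=1+\tfrac12|S|<c.$$
This proves (6).

Since $(\nu/c,\alpha)\in\{0,\pm1\}$ for all roots, we have
$$\mathcal A(\nu)=(\nu/c,\rho)=\tfrac12\sum_{\alpha>0}(\nu/c,\alpha)=\tfrac12\mu(\nu).$$

On a product of irreducible factors, take the sum of these functions. It is slow, and every capped fixed point satisfies $\mathcal A=\mu/2$ and $\mu\equiv n\pmod2$. The indices fall into at most $N$ classes modulo $2N$. After recapping, the points in each class have the same index, and hence the same action. Theorem D merges each class to one point, so $\operatorname{Arn}(M)\le N$. ∎

## References

[BHS] L. Buhovsky, V. Humilière, S. Seyfaddini, *A $C^0$ counterexample to the Arnold conjecture*, Invent. Math. 213 (2018).

[BK] K. Blakey, R. Krutowski, *On the strong Arnold conjecture for Grassmannians*, arXiv:2611.09694.

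[CGG] M. Chance, V. Ginzburg, B. Gürel, *Action-index relations for perfect Hamiltonian diffeomorphisms*, J. Symplectic Geom. 11 (2013).

[Fo] B. Fortune, *A symplectic fixed point theorem for $\mathbb{CP}^n$*, Invent. Math. 81 (1985).

[GG1] V. Ginzburg, B. Gürel, *Action and index spectra and periodic orbits in Hamiltonian dynamics*, Geom. Topol. 13 (2009).

[GG2] V. Ginzburg, B. Gürel, *Local Floer homology and the action gap*, J. Symplectic Geom. 8 (2010).

[GG3] V. Ginzburg, B. Gürel, *Conley conjecture for negative monotone symplectic manifolds*, Int. Math. Res. Not. (2012).

[Go] W. Gong, *Degenerate symplectic fixed points and Gromov–Witten invariants*, arXiv:2507.04191.

[J] H. Jiao, *A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$*, arXiv:2609.33626.

[JY] H. Jiao, H. Yuan, *Hamiltonian diffeomorphisms with one or two fixed points*, arXiv:2612.09909.

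[Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LO] H. V. Lê, K. Ono, *Cup-length estimates for symplectic fixed points*, in Contact and Symplectic Geometry, Cambridge Univ. Press, 1996.

[LT] E. Lerman, T. Tokieda, *On relative normal modes*, C. R. Acad. Sci. Paris 328 (1999).

[Ma] R. Mandelbaum, *Special handlebody decompositions of simply connected algebraic surfaces*, Proc. Amer. Math. Soc. 80 (1980).

[Mi] J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton Univ. Press, 1965.

[MP] D. McDuff, L. Polterovich, *Symplectic packings and algebraic geometry*, Invent. Math. 115 (1994).

[O] OpenAI, *Three fixed points on the symplectic quadric threefold*, preprint, 2026, github.com/openai/math.

[RO] Yu. Rudyak, J. Oprea, *On the Lusternik–Schnirelmann category of symplectic manifolds and the Arnold conjecture*, Math. Z. 230 (1999).

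[Sc] M. Schwarz, *A quantum cup-length estimate for symplectic fixed points*, Invent. Math. 133 (1998).

[Sm] S. Smale, *On the structure of manifolds*, Amer. J. Math. 84 (1962).

[SZ] D. Salamon, E. Zehnder, *Morse theory for periodic solutions of Hamiltonian systems and the Maslov index*, Comm. Pure Appl. Math. 45 (1992).

[T] F. Takens, *The minimal number of critical points of a function on a compact manifold and the Lusternik–Schnirelman category*, Invent. Math. 6 (1968).
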